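\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Alt}{\mathcal{A}}
\newcommand{\Sym}{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\id}{id}

\title{On finite groups of automorphisms of affine four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
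We classify the finite groups of polynomial automorphisms of $\C^4$ up to isomorphism: they are exactly the finite subgroups of $\GL_4(\C)$. We prove that such a group has a fixed point, unless possibly it is the product of $\Alt_5$ and a cyclic group. In particular, the fixed point problem in dimension four has a positive answer for all finite solvable groups, and the Jordan constant of $\Aut(\A^4)$ is $25920$.
\end{abstract}

\section*{Introduction}

Which finite groups act faithfully by polynomial automorphisms on the complex affine space $\A^n$ is not known in general. For $n\leq 2$ the answer is classical, since every finite subgroup of $\Aut(\A^n)$ is then conjugate to a linear group \cite{Kam}. In dimension four this fails, already for the symmetric group $\Sym_3$ \cite{FM}.\smallskip

A weaker property than linearizability would suffice for a classification, because a finite group with a fixed point acts faithfully on the tangent space at that point. Whether a fixed point always exists is the \emph{fixed point problem} for finite groups, see \cite{Kra,Ser} and \cite[\S2.2.3]{Pop}. Petrie and Randall \cite{PR} show that it does if the group $G$ has a series $P\trianglelefteq H\trianglelefteq G$ with $P$ and $G/H$ of prime power order and $H/P$ cyclic. By a theorem of Oliver \cite{Oli}, every other finite group acts smoothly without fixed points on some disc. These other groups include solvable ones such as $\Alt_4\times\Sym_3$, and abelian ones such as $(\mathbb{Z}/30\mathbb{Z})^2$. There are also results on fixed points and on the possible groups for actions in real dimension at most five \cite{BKS,GMZ}, but $\A^4$ has real dimension eight.\smallskip

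We settle the classification in dimension four. Recall that the \emph{Jordan constant} of a group is the least integer $J$ such that each of its finite subgroups has a normal abelian subgroup of index at most $J$.

\begin{thm}[Theorem \ref{classification}]
A finite group is isomorphic to a subgroup of $\Aut(\A^4)$ if and only if it is isomorphic to a subgroup of $\GL_4(\C)$. The Jordan constant of $\Aut(\A^4)$ is $25920$.
\end{thm}

This constant is finite by \cite{PS,Bir}. Popov \cite[\S2.2.3]{Pop} observes that it would be bounded by that of $\GL_4(\C)$ if all finite groups had fixed points. We obtain fixed points outside a single family of groups, all of which are linear. The statement holds for every smooth affine fourfold which is \emph{acyclic}, that is, which has the integral homology of a point.

\begin{thm}[Theorem \ref{main}]
Let $X$ be a smooth acyclic complex affine fourfold, and let $G\leq\Aut(X)$ be a finite group without fixed points. Then $G$ is the direct product of $\Alt_5$ and a cyclic group, and the factor $\Alt_5$ has no fixed point either. In particular, every finite solvable group acting on $X$ has a fixed point.
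\end{thm}

To our knowledge this is new even for abelian groups acting on $\A^4$. It reduces the fixed point problem for finite groups on $\A^4$ to the single group $\Alt_5$. We do not decide that case, and the classification does not depend on it.\smallskip

The proof has two parts. The first combines Smith theory with the generalized Fitting subgroup, an approach used by Guazzi, Mecchia and Zimmermann for real manifolds \cite{GMZ}. Apart from a few explicit groups, it produces an invariant surface with the rational homology of a point. The second part finds a fixed point on that surface. Smith theory does not apply there, because the integral homology of the surface may have torsion. We use instead the logarithmic Bogomolov--Miyaoka--Yau inequality on its cyclic quotients. Bounding the singularities of acyclic surfaces in this way is a standard technique, see \cite{GKMR,Pal}.\smallskip

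The paper is organized as follows. Section \ref{sec:prelim} contains the results that we quote on finite groups, acyclic varieties and affine surfaces. Section \ref{sec:surfaces} proves the fixed point theorem for surfaces. In Section \ref{sec:components} we determine the possible components of a group without fixed points on an acyclic fourfold. In Section \ref{sec:main} we prove the two theorems above.

\section{Preliminaries and notations}\label{sec:prelim}

This section fixes the notation and states the known results used later. All varieties are complex and all actions are algebraic. We write $e(Y)$ for the topological Euler characteristic of $Y$, and $C_m$ for the cyclic group of order $m$.

\subsection{Finite groups}

Let $G$ be a finite group. We denote by $O_p(G)$ its largest normal $p$-subgroup, and by $F(G)=\prod_pO_p(G)$ its Fitting subgroup. A \emph{component} of $G$ is a perfect subnormal subgroup $L$ such that $L/Z(L)$ is simple. Distinct components commute with each other and with $F(G)$, and their centers lie in $F(G)$. Their product is denoted by $E(G)$. The \emph{generalized Fitting subgroup} $F^*(G)=E(G)F(G)$ contains its own centralizer \cite[\S31]{Asc}.

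\begin{prop}\label{groups}
Let $L$ be a finite group and let $P$ be a Sylow $p$-subgroup of $L$.
\begin{enumerate}
\item \textup{(Focal subgroup theorem \cite[\S37]{Asc})} If $L$ is perfect, then $P$ is generated by the elements $x^{-1}y$, where $x,y\in P$ are conjugate in $L$.
\item \textup{\cite{Gla}} Suppose that $p=2$ and that $L$ has no nontrivial normal subgroup of odd order. An involution of $P$ which is conjugate in $L$ to no other element of $P$ is central in $L$.
\item \textup{\cite{GW}} If $L$ is nonabelian simple, $p=2$, and $P$ is dihedral (possibly of order $4$), then $L$ is $\Alt_7$ or $\PSL_2(q)$ with $q\geq5$ odd.
\item \textup{\cite{ABG}} If $L$ is nonabelian simple and does not contain $C_2^3$, then $L$ is one of
\[\PSL_2(q),\ \PSL_3(q),\ \PSU_3(q)\quad(q\text{ odd}),\qquad \PSU_3(4),\ \Alt_7,\ M_{11}.\]
\end{enumerate}
\end{prop}

\subsection{Actions on acyclic varieties}

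If a finite group acts faithfully on a smooth connected variety, then its fixed locus is smooth, and it acts faithfully on the tangent space at each fixed point. A finite group acting on $\A^1$ has a fixed point and acts through a cyclic group of rotations about it.

We say that a variety is \emph{$R$-acyclic} if it has the homology of a point with coefficients in $R$. An affine variety with an action of a finite group has the equivariant homotopy type of a finite complex \cite{PR}. Smith theory and the Lefschetz formula therefore give the following.

\begin{prop}[\cite{Bre,PR}]\label{smith}
Let $H$ be a finite group acting on a smooth affine variety $Y$.
\begin{enumerate}
\item If $Y$ is acyclic and $H$ is a $p$-group, then $Y^H$ is $\F_p$-acyclic. In particular it is nonempty, connected and $\Q$-acyclic.
\item Suppose that $Y$ is $\Q$-acyclic. If $H$ is cyclic, then $e(Y^H)=1$. If $H$ has a cyclic normal subgroup whose index is a power of a prime $q$, then $e(Y^H)\equiv1\pmod q$, and so $Y^H\neq\emptyset$.
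\item If $Y$ is acyclic and $H$ has a normal $p$-subgroup with cyclic quotient, then $Y^H\neq\emptyset$.
\end{enumerate}
\end{prop}

Let $X$ be a smooth acyclic affine variety and let $G\leq\Aut(X)$ be finite. For $g\in G$ of prime power order, let $\chi(g)$ be the trace of $g$ on $T_xX$, where $x\in X^g$. Since $X^g$ is connected, this number does not depend on $x$. Hence it depends only on the conjugacy class of $g$.

For a $p$-subgroup $P\leq G$, the restriction of $\chi$ to $P$ is the character of a faithful representation $V_P$, the tangent representation at any point of $X^P$. The isomorphism class of $V_P$ is invariant under the normalizer $N_G(P)$. In particular, if $P$ is abelian then $N_G(P)$ permutes the weights of $V_P$.

\begin{lem}\label{small}
If $P\leq G$ is a $p$-subgroup with $\dim X^P\leq1$, then $X^P$ is a point or an affine line, and $N_G(P)$ has a fixed point on it.
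\end{lem}
\begin{proof}
The only smooth $\Q$-acyclic affine curve is $\A^1$, and $N_G(P)$ preserves $X^P$.
\end{proof}

\subsection{Affine surfaces}

Let $Y$ be a normal affine surface with at most quotient singularities. We denote by $Y^\circ$ its smooth locus, by $\bar\kappa(Y^\circ)$ the logarithmic Kodaira dimension, and by $n_y$ the order of the local fundamental group at a singular point $y$. A \emph{cylinder} in $Y$ is a nonempty open subset of the form $B\times\A^1$, where $B$ is a curve. A \emph{$\Q$-homology plane} is a smooth $\Q$-acyclic affine surface.

\begin{prop}\label{surfaces}
Let $Y$ be as above.
\begin{enumerate}
\item \textup{(Logarithmic Bogomolov--Miyaoka--Yau inequality, see \cite{Lan} and \cite[\S2]{Pal})} If $\bar\kappa(Y^\circ)\geq0$, then
\[e(Y^\circ)+\sum_{y\in Y\setminus Y^\circ}\frac1{n_y}\geq0.\]
\item \textup{\cite{MS80,MS91}} Suppose that $\bar\kappa(Y^\circ)=-\infty$. If $Y$ is smooth, then it contains a cylinder. If $Y$ is $\Q$-acyclic, then it contains a cylinder or is the quotient of $\A^2$ by a finite linear group.
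\item \textup{\cite{Miy,MS91}} If $Y$ is $\Q$-acyclic, then the projection of any cylinder extends to a surjective morphism $\pi\colon Y\to\A^1$. Every fiber of $\pi$, with its reduced structure, is isomorphic to $\A^1$ and contains at most one singular point of $Y$.
\end{enumerate}
\end{prop}

We call a morphism $\pi$ as in (3) a \emph{ruling}. A finite group \emph{preserves} $\pi$ if each of its elements maps the general fibers of $\pi$ into fibers of $\pi$. It then preserves the field $\C(\pi)$ and the ring $\C[\pi]=\C(\pi)\cap\C[Y]$, so it acts on the base of $\pi$.

\section{Fixed points on $\Q$-homology planes}\label{sec:surfaces}

The aim of this section is a fixed point theorem for the groups which will later act on invariant surfaces. The idea is that a cyclic quotient with two or more singular points has a ruling preserved by all of its symmetries.

\begin{lem}\label{ruling}
Let $Y$ be a $\Q$-acyclic normal affine surface with at most quotient singularities. A finite group $\Delta\leq\Aut(Y)$ which preserves a ruling $\pi$ is abelian and has a fixed point.
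\end{lem}
\begin{proof}
The group $\Delta$ fixes a point of the base. The reduced fiber over this point is an affine line, so it contains a fixed point.

Let $K$ be the kernel of the action on the base, and let $\C(\pi)[u]$ be the coordinate ring of the generic fiber. An element $k\in K$ acts by $u\mapsto\lambda_ku+b_k$, where $\lambda_k$ is a root of unity and $b_k\in\C(\pi)$. The character $k\mapsto\lambda_k$ is injective, since a nontrivial translation has infinite order. Every $\delta\in\Delta$ fixes the constants and sends $u$ to a polynomial of degree one in $u$. Hence $\lambda_{\delta k\delta^{-1}}=\lambda_k$, and $K$ is central. As $\Delta/K$ is cyclic, $\Delta$ is abelian.
\end{proof}

\begin{lem}\label{normal}
Let $S$ be a $\Q$-homology plane and let $\Gamma\leq\Aut(S)$ be a finite group without fixed points. Let $C\trianglelefteq\Gamma$ have odd prime order $q$. Then $\Gamma/C$ is abelian, and all the isolated fixed points of $C$ have the same stabilizer in $\Gamma$.
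\end{lem}
\begin{proof}
The locus $S^C$ is the disjoint union of $k$ points and a smooth affine curve $B$, which may be empty or disconnected. Both parts are $\Gamma$-invariant, and $k+e(B)=1$ by Proposition \ref{smith}(2). Since $\Gamma$ has no fixed point, $k\neq1$.

Suppose that $k=0$. A connected smooth affine curve other than $\A^1$ has nonpositive Euler characteristic. Hence $B$ has $r\geq1$ components isomorphic to $\A^1$. We have $r\geq2$, because an invariant affine line would contain a fixed point. The complement $U$ of these $r$ lines is a $\Gamma$-invariant smooth affine surface with $e(U)=1-r<0$. By Proposition \ref{surfaces}, it contains a cylinder, which defines a ruling $\pi$ of $S$ whose general fibers lie in $U$.

Each removed line is disjoint from the general fibers, so it is the support of a fiber. We may assume that one of them lies over $0$. Then $\pi$ is a unit on $U$, and so it is constant on every affine line in $U$. Thus $\Gamma$ preserves $\pi$, and it has a fixed point by Lemma \ref{ruling}. This contradiction shows that $k\geq2$.\smallskip

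Now let $Y=S/C$. This is a $\Q$-acyclic normal affine surface. Its singular points are the images of the $k$ isolated fixed points, and each has local fundamental group of order $q$. As $k\geq2$ and $q\geq3$, we have
\[e(Y^\circ)+\frac kq=1-k+\frac kq<0.\]
A quotient of $\A^2$ by a finite linear group has at most one singular point. Proposition \ref{surfaces} therefore gives a ruling $\pi\colon Y\to\A^1$, with the singular points in distinct fibers.

A fiber through a singular point has multiplicity at least $2$. Otherwise it would be a generically reduced Cartier divisor on a normal surface, hence reduced. It would then be isomorphic to $\A^1$, and $Y$ would be smooth along it. Let $a_1\neq a_2$ be the images under $\pi$ of two singular points.

We claim that $f=\pi\circ\iota$ is constant for every morphism $\iota\colon\A^1\to Y^\circ$. Suppose that the polynomial $f$ has degree $d>0$. The reduced fibers of $\pi$ are Cartier on $Y^\circ$, so all the roots of $f-a_1$ and $f-a_2$ are multiple. Then $f'$ has at least $d/2+d/2$ roots counted with multiplicity, which is impossible. This proves the claim.

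The general fibers of $\pi$ and their translates are affine lines in $Y^\circ$, so the claim shows that $\Gamma/C$ preserves $\pi$. This group acts faithfully on $Y$, and it is abelian by Lemma \ref{ruling}.

Finally, let $x$ be an isolated fixed point of $C$, with image $y\in Y$. The point $x$ is the only preimage of $y$, and $y$ is the only singular point in its fiber. Hence $\Gamma_x$ is the stabilizer of $\pi(y)$. Since $\Gamma_x\neq\Gamma$ and $\Gamma$ acts on the base by rotations, $\Gamma_x$ is the kernel of the action on the base. This does not depend on $x$.
\end{proof}

\begin{defin}
A finite group is \emph{admissible} if it is supersolvable and has an abelian normal subgroup of odd order whose index is a power of $2$.
\end{defin}

Abelian groups are admissible, and so are quotients of admissible groups.

\begin{prop}\label{plane}
An admissible group acting on a $\Q$-homology plane has a fixed point.
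\end{prop}
\begin{proof}
Suppose that an admissible group $\Gamma$ acts without fixed points on a $\Q$-homology plane $S$. We may assume that the action is faithful. Let $A\trianglelefteq\Gamma$ be abelian of odd order, with $\Gamma/A$ a $2$-group. By Proposition \ref{smith}(2), the group $A$ is not cyclic. Choose a noncyclic Sylow $q$-subgroup $Q$ of $A$. By the same proposition $Q$ has a fixed point, so it embeds in $\GL_2(\C)$. Its $q$-torsion subgroup $\Omega$ is therefore isomorphic to $C_q^2$.

View $\Omega$ as a representation of $\Gamma/A$ over $\F_q$. It has an invariant line because $\Gamma$ is supersolvable, and this line has an invariant complement by Maschke's theorem. Thus $\Omega=C\times C'$ with $C$ and $C'$ normal in $\Gamma$ of order $q$. By Lemma \ref{normal}, both $\Gamma/C$ and $\Gamma/C'$ are abelian. Hence $\Gamma$ is abelian, and Lemma \ref{normal} applies to all the $q+1$ subgroups of order $q$ in $\Omega$.

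For each $g\in\Gamma$, the group $\langle g\rangle Q$ has a fixed point by Proposition \ref{smith}(2). It follows that
\[\Gamma=\bigcup_{x\in S^Q}\Gamma_x.\]
A group is not the union of two proper subgroups. So there are three points $x_1,x_2,x_3\in S^Q$ with pairwise distinct stabilizers.

Let $I_j$ be the set of subgroups of order $q$ in $\Omega$ for which $x_j$ is an isolated fixed point. In a suitable basis of $T_{x_j}S$, the group $\Omega$ consists of all the diagonal matrices of order dividing $q$. Exactly two of its subgroups of order $q$ fix a nonzero vector, so $|I_j|=q-1$. The sets $I_1,I_2,I_3$ are pairwise disjoint by Lemma \ref{normal}. We obtain $3(q-1)\leq q+1$, which contradicts $q\geq3$.
\end{proof}

\section{The components of a group without fixed points}\label{sec:components}

In this section $X$ is a smooth acyclic affine fourfold and $G\leq\Aut(X)$ is a finite group \emph{without fixed points}. We use the tangent representations to restrict the components of $G$.\smallskip

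We abbreviate $O_p=O_p(G)$ and $E=E(G)$. Let $W_p$ be the sum of the nontrivial irreducible constituents of $V_{O_p}$, and let $w_p=\dim W_p$. The representation $W_p$ of $O_p$ is faithful, and its class is $G$-invariant. Lemma \ref{small} gives
\begin{equation}\label{codim}
w_p=4-\dim X^{O_p}\leq2\qquad\text{for every prime }p.
\end{equation}

\begin{lem}\label{a4}
Let $T\leq G$ be isomorphic to $\Alt_4$, and let $D\leq T$ be its subgroup of order $4$.
\begin{enumerate}
\item The locus $X^D$ is an affine line, and $N_G(D)$ has a fixed point. The tangent space at this point is the sum $V_3\oplus V_1$ of irreducible representations of $T$ of dimensions $3$ and $1$.
\item If the elements of order $3$ in $T$ are conjugate in $G$ to their inverses, then $T$ fixes $X^D$ pointwise.
\end{enumerate}
Moreover, $G$ has no subgroup isomorphic to $\Alt_6$.
\end{lem}
\begin{proof}
The group $T$ has a fixed point by Proposition \ref{smith}(3). Every faithful representation of $T$ of dimension $4$ has the form $V_3\oplus V_1$, and its space of $D$-invariants is $V_1$. So (1) follows from Lemma \ref{small}. An element $a\in T$ of order $3$ has trace $0$ on $V_3$, so $\chi(a)$ is its eigenvalue on $V_1$. Under the assumption of (2) this number is real, hence equal to $1$. Then $T$ acts trivially on a tangent line to $X^D$, and therefore on $X^D$.

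Suppose that $\Alt_6\leq G$, and let $P\cong C_3^2$ be a Sylow $3$-subgroup of $\Alt_6$. Its normalizer in $\Alt_6$ has two orbits on the nontrivial characters of $P$, each of the form $\{\alpha^{\pm1},\beta^{\pm1}\}$ with $\alpha,\beta$ independent. The weights of $V_P$ form one such orbit. Hence some $a\in P$ has no eigenvalue $1$ on $V_P$, and $X^a$ is a point. However, every element of order $3$ in $\Alt_6$ lies in a subgroup isomorphic to $\Alt_4$, and it has the eigenvalue $1$ on the corresponding $V_3$. This is a contradiction.
\end{proof}

\begin{lem}\label{list}
Every component $L$ of $G$ is isomorphic to $\Alt_5$, $\PSL_2(7)$ or $\SL_2(5)$. In the last case, the fixed locus of the central involution of $L$ is a surface, and it is equal to $X^{O_2}$.
\end{lem}
\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $L$, and let $z\in P\cap Z(L)$ have order $m$. The $\lambda$-eigenspace of $z$ in $V_P$ is a representation of $P$ with character
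\[x\longmapsto\frac1m\sum_{j=0}^{m-1}\lambda^{-j}\chi(z^jx).\]
This character takes equal values on elements conjugate in $L$, and hence so does the determinant of the representation. By Proposition \ref{groups}(1), the group $P$ acts with determinant $1$ on each eigenspace of $z$. Taking $z=1$ gives $P\leq\SL(V_P)$.

If $z\neq1$, then $z\in O_p$, so by \eqref{codim} at most two of its eigenvalues differ from $1$. The determinant condition forces the eigenvalues to be $-1,-1,1,1$. Thus $p=2$, $w_2=2$ and $z$ acts on $W_2$ as $-\id$. We conclude that $|Z(L)|\leq2$. If $Z(L)=\langle z\rangle$ is nontrivial, then the connected surfaces $X^{O_2}\subseteq X^z$ coincide.

From now on let $p=2$. If an element of $P$ acted on $V_P$ as $-\id$, it would be the only element of $P$ of trace $-4$. It would be central in $L$ by Proposition \ref{groups}(2), contrary to what we just proved. So every involution of $P$ has eigenvalues $-1,-1,1,1$.\smallskip

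Suppose first that $Z(L)=\langle z\rangle$ has order $2$. The eigenspaces of $z$ give an embedding $P\leq\SL_2(\C)\times\SL_2(\C)$. As $-\id\notin P$, the element $z$ is the only involution of $P$. Thus $P$ is cyclic or generalized quaternion, and it is not cyclic because $L$ is perfect. Proposition \ref{groups}(3), applied to $L/Z(L)$, shows that $L$ is $\SL_2(q)$ with $q\geq5$ odd, or the double cover $2.\Alt_7$.

In the first case let $H$ be a Borel subgroup and $U$ its unipotent radical. In the second let $H$ be the preimage of $C_7\rtimes C_3$ and $U$ its subgroup of order $7$. In both cases $z\in H$ and $H/U$ is cyclic, so $H$ has a fixed point. There the eigenspaces of $z$ split the tangent space into two representations of $H$ of dimension $2$. Hence $H$ has an orbit of length at most $2$ on the nontrivial characters of $U$. These orbits have length $(q-1)/2$ in the first case and $3$ in the second. Therefore $L\cong\SL_2(5)$.\smallskip

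Suppose now that $L$ is simple. Every subgroup $C_2^3$ of $\SL_4(\C)$ contains $-\id$, so $L$ appears in Proposition \ref{groups}(4). We go through the list.
\begin{enumerate}
\item The groups $\PSL_2(9)$, $\Alt_7$ and $M_{11}$ contain $\Alt_6$. They are excluded by Lemma \ref{a4}.
\item In $\PSL_2(q)$, a Borel subgroup has orbits of length $(q-1)/2$ on the nontrivial characters of its unipotent radical. Hence $(q-1)/2\leq4$, which leaves $q=5$ and $q=7$.
\item In $\PSL_3(q)$ or $\PSU_3(q)$ with $q$ odd, let $U$ be a Sylow subgroup in the defining characteristic. Then $[U,U]=Z(U)\neq1$, and a diagonal element normalizing $U$ inverts $Z(U)$. The faithful representation $V_U$ has an irreducible constituent whose central character $\lambda$ is nontrivial, and this constituent has dimension at least $3$. Its conjugate, with central character $\lambda^{-1}\neq\lambda$, also occurs. This gives $\dim V_U\geq6$, which is impossible.
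\item In $\PSU_3(4)$, the group $P$ is nonabelian with center $C_2^2$. The three central involutions have trace $0$, so $Z(P)$ has four distinct weights on $V_P$. Then $P$ preserves the four weight lines and is abelian, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\begin{lem}\label{s5}
The group $G$ is not isomorphic to $\Sym_5$.
\end{lem}
\begin{proof}
Suppose that $G=\Sym_5$. The cycle $c=(1234)$ normalizes a subgroup $R$ of order $5$, and permutes its four nontrivial characters cyclically. These characters are therefore the weights of $V_R$, and $X^R$ is a single point $x$, fixed by $c$. Since $c$ permutes the four weight lines cyclically, its eigenvalues are $1,i,-1,-i$. So $\chi(c)=0$ and $X^c$ is an affine line.

Let $\Sym_4$ be the stabilizer of the letter $5$, and let $D$ be its normal subgroup of order $4$. By Lemma \ref{a4}, the group $\Sym_4$ fixes a point $y$ of the line $X^D$. The representation $T_yX$ of $\Sym_4$ is the sum of irreducible representations of dimensions $3$ and $1$. As $\chi(c)=0$, it is either the permutation representation or its twist by the sign character.

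In the first case $\Sym_4$ fixes $X^D$ pointwise, so $X^D=X^c$. Then $x$ is fixed by $\Sym_4$ and by $R$, which generate $G$.

In the second case $(12)$ has eigenvalues $1,-1,-1,-1$, so $X^{(12)}$ is an affine line through $y$. The symmetric group on $\{3,4,5\}$ acts on this line through a cyclic quotient, so $(345)$ fixes it pointwise. Then $y$ is fixed by $\Sym_4$ and by $(345)$, which generate $G$. Both cases contradict $X^G=\emptyset$.
\end{proof}

\begin{prop}\label{simple}
If $G$ has a simple component $L$, then $L\cong\Alt_5$ and $G=L\times C$ with $C$ cyclic. Moreover, $L$ has no fixed point.
\end{prop}
\begin{proof}
By Lemma \ref{list}, the group $L$ is $\Alt_5$ or $\PSL_2(7)$. Both contain a subgroup $T\cong\Alt_4$, and in both the elements of order $3$ are conjugate to their inverses. Let $D\leq T$ have order $4$, and let $C=C_G(L)$. At a fixed point of $N_G(D)$, the group $C$ acts by scalars on each of the summands $V_3$ and $V_1$ of Lemma \ref{a4}. Hence $C$ is abelian. Any other component would lie in $C$, so $L=E$. In particular $L$ and $C$ are normal in $G$, and $C\leq F(G)$. By \eqref{codim}, every Sylow subgroup of $C$ acts trivially on $V_3$. Thus $C$ acts faithfully on $V_1$ and is cyclic.

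Suppose that $L\cong\PSL_2(7)$, and let $P$ be a Sylow $2$-subgroup of $L$. It contains two subgroups $D_1,D_2$ isomorphic to $C_2^2$. Their normalizers in $L$ are $T_1P$ and $T_2P$, where $D_i\leq T_i\cong\Alt_4$, and these normalizers generate $L$. By Lemma \ref{a4}, the group $T_i$ fixes pointwise the line $X^{D_i}$, which contains $X^P$. Hence $X^L=X^P$ is a point or an affine line. It is $G$-invariant, so $G$ has a fixed point. This contradiction shows that $L\cong\Alt_5$, and $G/C$ is $\Alt_5$ or $\Sym_5$.

Let $R\leq L$ have order $5$, and suppose that $G/C\cong\Sym_5$. Then $N_G(R)$ is transitive on the four nontrivial characters of $R$. So $X^R$ is a point $x$, and $N_G(R)$ acts irreducibly on $T_xX$. A subgroup of prime order in $C$ would be normal in $N_G(R)$, and its fixed locus would be a connected threefold through $x$. This contradicts irreducibility, so $C=1$ and $G\cong\Sym_5$. Lemma \ref{s5} excludes this. Therefore $G=L\times C$.

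Finally, suppose that $L$ fixes a point $x$. If $T_xX$ is an irreducible representation of $L$, then it has no nonzero $R$-invariants, and $X^L=X^R=\{x\}$. Otherwise $T_xX$ is the sum of an irreducible representation of dimension $3$ and a trivial one. Then $X^L$ has dimension $1$ at $x$, so it equals the affine line $X^D$. In both cases $G$ has a fixed point on $X^L$, a contradiction.
\end{proof}

\begin{prop}\label{binary}
If $E\neq1$ and no component of $G$ is simple, then $E\cong\SL_2(5)$, and $X^{O_2}$ is a surface on which $E$ acts trivially.
\end{prop}
\begin{proof}
Let $L$ be a component. By Lemma \ref{list}, we have $L\cong\SL_2(5)$, and $S=X^{O_2}$ is the fixed surface of the central involution $z$ of $L$. A Sylow $2$-subgroup $P$ of $L$ is quaternion of order $8$. It acts on the $z$-invariant plane in $V_P$ by two characters of $P/\langle z\rangle$. The normalizer $N_L(P)$ is transitive on the three nontrivial characters of this quotient, so both characters are trivial. Hence $X^P=S$. The kernel of the action of $L$ on $S$ is a normal subgroup containing $P$, so it is $L$.

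It follows that $E$ fixes $S$ pointwise and acts faithfully on the normal plane at a point of $S$. Each component acts irreducibly on this plane. Since distinct components commute, Schur's lemma shows that there is only one.
\end{proof}

\section{Finite groups acting on acyclic fourfolds}\label{sec:main}

We now combine the two previous sections. It remains to see that a group without fixed points and without simple components would act on an invariant surface through an admissible quotient.

\begin{thm}\label{main}
Let $X$ be a smooth acyclic complex affine fourfold, and let $G\leq\Aut(X)$ be a finite group without fixed points. Then $G\cong\Alt_5\times C_m$ for some $m\geq1$, and the factor $\Alt_5$ has no fixed point either.
\end{thm}
\begin{proof}
We keep the notation of Section \ref{sec:components}. By Proposition \ref{simple}, it is enough to show that $G$ has a simple component. Suppose that it has none. By Proposition \ref{binary}, the group $E$ is trivial or isomorphic to $\SL_2(5)$. In particular $|\Out(E)|\leq2$.\smallskip

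We first describe the action of $G$ on each $O_p$ by conjugation. If $O_p$ is abelian, then $G$ permutes the weights of the faithful representation $W_p$. By \eqref{codim}, it acts on $O_p$ through a group of order at most $2$, and it acts trivially if $w_p\leq1$. This applies to every odd $p$, because a group of odd order has no irreducible representation of dimension $2$.

If $O_2$ is nonabelian, then $W_2$ is irreducible of dimension $2$. Since its class is $G$-invariant, Schur's lemma gives a homomorphism $G\to\PGL(W_2)$ with kernel $C_G(O_2)$. The image contains the noncyclic $2$-group $O_2/Z(O_2)$ as a normal subgroup. It is therefore a dihedral $2$-group, $\Alt_4$ or $\Sym_4$. So, whether or not $O_2$ is abelian, the image of $G$ in $\Out(O_2)$ embeds in $\Sym_3$.

An element of $G$ which induces inner automorphisms on $E$ and on every $O_p$ belongs to $F^*(G)$, because $F^*(G)$ contains its centralizer. We obtain an embedding
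\begin{equation}\label{top}
G/F^*(G)\hookrightarrow\Sym_3\times C_2^r
\end{equation}
for some $r\geq0$.\smallskip

We claim that $\overline G=G/EO_2$ is admissible. Let $O=\prod_{p\neq2}O_p$, and let $\overline O=F^*(G)/EO_2$ be its image in $\overline G$. By \eqref{top}, the group $\overline G/\overline O$ has a normal subgroup of order $1$ or $3$ whose index is a power of $2$. Let $A\trianglelefteq\overline G$ be the preimage of this subgroup. It has odd order, and $G$ acts on $O$ through a $2$-group, so $A$ centralizes $\overline O$. As $A/\overline O$ is cyclic, $A$ is abelian. The chief factors of $\overline G$ inside $\overline O$ have prime order, since $G$ acts on each Sylow subgroup of $O$ through a group of order at most $2$. So do those above $\overline O$, since $|A/\overline O|\leq3$ and $\overline G/A$ is a $2$-group. Thus $\overline G$ is supersolvable, and the claim follows.\smallskip

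Suppose that $w_2=2$. Then $X^{O_2}$ is a $\Q$-homology plane by Proposition \ref{smith}(1), and $G$ acts on it through $\overline G$ by Proposition \ref{binary}. Proposition \ref{plane} gives a fixed point, a contradiction.

Hence $w_2\leq1$. Then $O_2$ is central, and $E=1$ by Proposition \ref{binary}. The group $F(G)$ is abelian and equal to its centralizer, so $G/F(G)$ is a $2$-group. Thus $G/O$ is a $2$-group. The chief factors inside $O$ have prime order as before, so $G$ itself is admissible. If $w_p=2$ for some odd $p$, then Proposition \ref{plane} gives a fixed point on the $\Q$-homology plane $X^{O_p}$. Otherwise every $O_p$ is cyclic and central. Then $G=F(G)$ is cyclic, and it has a fixed point by Proposition \ref{smith}(2). Both alternatives contradict the assumption.
\end{proof}

\begin{thm}\label{classification}
Every finite group acting faithfully on a smooth acyclic complex affine fourfold is isomorphic to a subgroup of $\GL_4(\C)$. In particular, $\Aut(\A^4)$ and $\GL_4(\C)$ have the same finite subgroups up to isomorphism, and the Jordan constant of $\Aut(\A^4)$ is $25920$.
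\end{thm}
\begin{proof}
If the group has a fixed point, it acts faithfully on the tangent space at that point. Otherwise it is isomorphic to $\Alt_5\times C_m$ by Theorem \ref{main}, and it embeds in $\GL_3(\C)\times\GL_1(\C)$. Conversely, $\GL_4(\C)$ is a subgroup of $\Aut(\A^4)$. The two groups therefore have the same Jordan constant, and that of $\GL_4(\C)$ is $25920$ \cite{Col}.
\end{proof}

\begin{rmk}
The exception in Theorem \ref{main} does occur for differentiable actions. The group $\Alt_5$ acts smoothly on the six-dimensional sphere with exactly one fixed point \cite{Mor}, so it acts without fixed points on $\mathbb{R}^6$ and on $\mathbb{R}^8$. We do not know whether it can act algebraically without fixed points on $\A^4$.
\end{rmk}

\begin{rmk}
A new difficulty appears in dimension five. The group $\Alt_7$ does not embed in $\GL_5(\C)$, but its Sylow subgroups have faithful representations of dimension $5$ whose characters agree on conjugate elements. For the primes $2$, $3$ and $5$, take the character which counts the fixed letters minus two. For the prime $7$, take the weights $1,1,\zeta,\zeta^2,\zeta^4$, where $\zeta$ is a primitive seventh root of unity. So the existence of the function $\chi$ does not by itself exclude an action of $\Alt_7$ on $\A^5$.
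\end{rmk}

\end{document}
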